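\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\cur}[1]{[\![#1]\!]}
\newcommand{\res}{\mathbin{\llcorner}}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title{Embeddedness of the movable boundary in the thread problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A soap film spanning a rigid wire and an inextensible thread minimizes area under a constraint on the length of its movable boundary. Among oriented surfaces of arbitrary topology in $\R^3$, Ecker showed in 1989 that the thread of a minimizer consists of $C^{1,1}$ arcs, which could touch and branch.

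We prove that they never do. For every wire and every minimizer, the thread is an embedded real analytic curve of constant curvature away from the wire. Unless the thread is straight, the film near each of its points lies on a single embedded minimal disk. This proves a conjecture of Rosales.

For Alt's version of the problem, whose solutions are countable unions of disks, we prove the finiteness conjecture of Stephens: if the curvature of the wire has finitely many local maxima, there are finitely many disks. If the curvature is also positive, their number is bounded independently of the length of the thread.
\end{abstract}

\maketitle

\section{Introduction}

The edge of a tensile roof is usually a cable. The designer fixes its length and its anchors, and the membrane decides where it goes. Frei Otto and his collaborators found such shapes by dipping frames made of wires and threads into soap solution \cite{IL}. The mathematical model is the \emph{thread problem}: to find a surface of least area bounded by a fixed curve, the wire, and by a movable curve of given length, the thread. Wherever a solution is smooth, it is minimal and the thread satisfies
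\begin{equation}\label{eq:thread}
c''=\kappa\,\nu .
\end{equation}
Here $c$ is parametrized by arclength, $\nu$ is the outer conormal and $\kappa$ is a constant. So the thread is an asymptotic line of constant curvature.

Boutillier, Hauswirth and Rodr\'iguez \cite{BHR} recently obtained two symmetric families of embedded minimal surfaces with this boundary condition, by conjugation. They point out two gaps in the variational theory: the movable boundary of a minimizer is not known to be embedded, and the topology of the minimizer is not controlled. This paper addresses both questions, without any symmetry assumption.

\medskip
\noindent\textbf{Threads bounding surfaces of arbitrary topology.}
Ecker \cite{E} posed the problem for integral currents, and Pilz \cite{P} for flat chains modulo two. For currents in $\R^3$, Ecker proved that away from the wire the thread is locally a finite sum of $C^{1,1}$ arcs which meet only tangentially and with the same orientation. We call these arcs \emph{strands}. Where strands touch or separate, the boundary regularity theorems of Hardt--Simon \cite{HS} and White \cite{W} do not apply.

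Rosales \cite{R1,R2} studied these points. He proved regularity when the tangent cone of the film is a plane with two different positive multiplicities. The remaining cones are open books, that is, unions of half-planes. For these his results assume that the film is a finite union of $C^1$ surfaces with boundary, and infinite topology at a point of the thread remained possible. In the setting of the $c$-Plateau problem, whose solutions solve the thread problem, he conjectured that one-dimensional free boundaries in $\R^3$ are always smooth \cite{R1}. We prove the following theorem; the definitions are in Subsection~\ref{sub:problem}.

\begin{theorem}\label{th:main}
Let $T$ be a solution of the thread problem in $\R^3$ whose wire is an arbitrary integral $1$-current $\Gamma$. Let $S=\partial T-\Gamma$ be its thread and $U=\R^3\setminus\spt\Gamma$. Then $\spt S\cap U$ is a real analytic curve, properly embedded in $U$, and $S$ has constant multiplicity on each of its components. Moreover, one of the following holds.
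\begin{enumerate}
\item[(i)] All the components are straight segments.
\item[(ii)] There is $\kappa>0$ such that, near each point of $\spt S\cap U$,
\begin{equation}\label{eq:structure}
T=(Q+m)\cur{M^+}+m\cur{M^-},\qquad S=Q\cur{c}.
\end{equation}
Here $Q\geq1$ and $m\geq0$ are integers, and $M^\pm$ are the two halves into which an analytic arc $c$ divides an oriented embedded minimal disk. The arc $c$ satisfies \eqref{eq:thread}, with $\nu$ the outer conormal of $M^+$.
\end{enumerate}
\end{theorem}

In case (i) the thread is taut, and the film along it is described by \cite{W}. The proof uses only competitors that differ from $T$ in a compact subset of $U$. It therefore applies to the $c$-Plateau problem and proves the conjecture of Rosales. The theorem also applies to minimizers of $\M(S)+\lambda\M(T)$ with $\lambda>0$, that is, to integral flat norm decompositions of curves. For the classical extreme wires, multiplicities do not occur.

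\begin{corollary}\label{c:extreme}
Let $\Gamma$ be a finite union of disjoint embedded $C^2$ arcs and Jordan curves lying on a smooth closed surface of positive curvature. In case {\rm(ii)}, $T$ has multiplicity one. Thus, away from the wire, it is an embedded minimal surface whose boundary is the thread, counted once.
\end{corollary}

\noindent\textbf{Threads bounding disks.}
In the original formulation of Alt \cite{A}, the thread may rest on the wire and lift off countably many times. The film is then a countable union of disks, called crescents. Their regularity along the thread was studied by Nitsche \cite{N}, Alt, and Dierkes--Hildebrandt--Lewy \cite{DHL}. Stephens \cite{St} observed in experiments that small crescents straddle maxima of the curvature of the wire. He conjectured that finitely many maxima allow only finitely many crescents, and that for a generic $C^4$ wire their number is bounded in terms of the wire alone. We prove both statements.

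\begin{theorem}\label{th:finite}
Let $\Gamma$ be an embedded $C^2$ arc in $\R^3$, parametrized by arclength, with curvature $k$. Assume that the set of local maximum points of $k$ has a finite number $n_\Gamma$ of components, as happens when $\Gamma$ is real analytic. Then every Alt minimizer has finitely many crescents.

If moreover $k>0$, there are at most $n_\Gamma+C$ crescents. The constant $C$ depends only on the length of $\Gamma$, on $\min k$ and $\max k$, and on the modulus of continuity of $\Gamma''$.
\end{theorem}

The two theorems concern different classes of competitors. We do not claim that Alt's disks are embedded, nor do we describe the currents of Theorem~\ref{th:main} at points of the wire.

\medskip
\noindent\textbf{Equilibrium of strands in contact.}
The main idea behind Theorem~\ref{th:main} is mechanical. Suppose that $Q$ strands run close to the $s$-axis, at positions $z_k(s)\in\R^2$, and that the film leaves the axis in the unit directions $w_1,\dots,w_Q$. The film attaches its sheets to the strands in the way that saves most area, and the saving per unit length is
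\begin{equation}\label{eq:V}
V(z)=\max_{\sigma}\sum_{k=1}^Q z_k\cdot w_{\sigma(k)},
\end{equation}
where $\sigma$ runs over the permutations. With $s$ as time, the strands move like particles in the potential $\kappa V$. At a tangential contact the energy of their relative motion is zero. Since energy is conserved, they cannot separate, and this forces $w_1=\dots=w_Q$.

We justify this picture by a blow-up at scale $r$ along the thread and $r^2$ across it. It requires no information on the topology of the film between the strands. Theorem~\ref{th:finite} comes from a first variation identity for the vector field that contracts a crescent towards the wire.

\section{Preliminaries}

\subsection{The thread problem}\label{sub:problem}
We use the notation of \cite{F,Si} for currents. We write $\delta T(X)=\int\dv_TX\,d\|T\|$ for the first variation of mass. The image of $T$ under $x\mapsto(x-q)/r$ is $T_{q,r}$, and $T_r=T_{0,r}$. We call $T'$ a \emph{part} of $T$ if $\|T\|=\|T'\|+\|T-T'\|$.

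Let $\Gamma$ and $T$ be compactly supported integral currents in $\R^3$, of dimensions $1$ and $2$, and let $S=\partial T-\Gamma$. For an integral $2$-current $R$ we set
\[
\Delta A=\M(T+R)-\M(T),\qquad \Delta L=\M(S+\partial R)-\M(S).
\]
We say that $T$ is a \emph{solution of the thread problem} if no $R$ has $\Delta L\leq0$ and $\Delta A<0$. Ecker tests only $\Delta L=0$. This is equivalent, because many tiny disks add any given length with arbitrarily little area. By the compactness theorem, $\M(T)$ attains its minimum under any constraint $\M(S)\leq L$ that can be met, and the minimizer is a solution. Every solution is area-minimizing for its own boundary.

\medskip
Now let $\Gamma$ be an embedded $C^2$ arc of length $|\Gamma|$, parametrized by arclength. A \emph{crescent} is a nonconstant map $X\in C^0\cap H^1$ from the closed unit disk to $\R^3$ which sends the lower half-circle monotonically onto an arc $\Gamma(I)$. Its restriction $\gamma$ to the upper half-circle is its \emph{free arc}. Let $L$ lie strictly between $|\Gamma|$ and the distance between the endpoints of $\Gamma$. An \emph{Alt minimizer} minimizes the total Dirichlet integral among countable families of crescents whose intervals have disjoint interiors and which satisfy $|\Gamma|+\sum(|\gamma|-|I|)\leq L$.

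\begin{theorem}[{\cite{A,DHL}; see \cite[Section 2]{St} and \cite[Chapter 5]{DHT}}]\label{th:alt}
Alt minimizers exist. Their crescents are harmonic and conformal, and extend analytically across the open upper half-circle. For each minimizer there is $\kappa>0$ such that every free arc, parametrized by arclength, satisfies $\gamma''=\kappa\nu$.
\end{theorem}

By Morrey's lemma on almost conformal reparametrizations, an Alt minimizer also minimizes the total area. In comparing areas we may replace a crescent by a Lipschitz disk with the same boundary curve and almost the same area. Hence we may glue disks along boundary arcs.

\subsection{Area-minimizing currents}
We use the following standard facts about area-minimizing $2$-currents in $\R^3$; see \cite[Chapter 7]{Si}. Their parts are area-minimizing. Away from the boundary they are smooth embedded surfaces with locally constant multiplicity. If a sequence of them converges, with locally bounded masses and boundary masses, then the limit is area-minimizing and the mass measures converge. Away from the boundaries, the supports converge too, and the currents are locally sums of ordered minimal graphs, oriented like the limit, which converge smoothly.

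\begin{theorem}[\cite{HS}]\label{th:HS}
Let $T$ be area-minimizing and suppose that, near $p\in\spt\partial T$, its boundary is an embedded $C^{1,1}$ arc of multiplicity one. Then one of the following holds near $p$.
\begin{enumerate}
\item $T$ is an embedded $C^{1,\alpha}$ surface with boundary, of multiplicity one, for some $\alpha>0$.
\item $\spt T$ is a minimal disk containing the arc, and the multiplicities on the two sides are $m+1$ and $m\geq1$.
\end{enumerate}
\end{theorem}

\subsection{Boundary tangent cones}
We write points of $\R^3$ as $(s,y)\in\R\times\R^2$, identify $\R^2$ with $\mathbb C$, and put $\rho=|y|$ and $\Pi(s,y)=(s,\rho)$. Let $\ell$ be the $s$-axis. For a unit vector $w\in\R^2$, let $H_w=\{(s,tw):t\geq0\}$, oriented so that $\partial\cur{H_w}=\cur\ell$.

If $\partial T=Q\cur\ell$ in the ball $B_r$ centred at the origin, the constancy theorem shows that $\Pi_\#(T\res B_r)$ is a half-disk with multiplicity $Q$. Hence
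\begin{equation}\label{eq:calib}
\|T\|(B_r)\geq (T\res B_r)(ds\wedge d\rho)=Q\pi r^2/2 .
\end{equation}
The next result builds on the work of Hirsch and Marini \cite{HM}. We state it in $\R^3$.

\begin{theorem}[{\cite[Sections 2 and 4]{DNS}}]\label{th:DNS}
Let $Q\geq1$. Every area-minimizing cone with boundary $Q\cur\ell$ has one of the forms
\[
{\rm(a)}\ \ \sum_{k=1}^Q\cur{H_{w_k}},\qquad\qquad
{\rm(b)}\ \ (Q+m)\cur{H_w}-m\cur{H_{-w}},\quad m\geq1 .
\]
Let $T$ be an integral current with $\partial T=Q\cur\ell$ near the origin. Suppose that $\|T\|(B_r)\leq(1+Cr)\|T+\partial Y\|(B_r)$ for all small $r$ and all integral $3$-currents $Y$ supported in $B_r$. Then there are such a cone $\mathbf C$ and $\beta>0$ for which $T_r-\mathbf C=R_r+\partial Y_r$ in $B_1$, with integral currents satisfying $\|R_r\|(B_1)+\|Y_r\|(B_1)=O(r^\beta)$.
\end{theorem}

\section{Structure of solutions to the thread problem}

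Until the end of Subsection~\ref{sub:emb}, $T$ is a solution with $\|S\|(U)>0$. We begin with some general properties. The multiplier and the strands are due to Ecker \cite[Theorems 2.3 and 3.4]{E}. We include proofs because we need the quantitative inequality \eqref{eq:penal}. The first lemma says that the thread cannot be shortened at a quadratic cost in area.

\begin{lemma}\label{l:cheap}
Let $B\subset U$ be a closed ball with $\|S\|(U\setminus B)>0$. There is no constant $K$ such that, for every small $t>0$, some $R$ supported in $B$ has $\Delta L\leq-t$ and $\Delta A\leq Kt^2$.
\end{lemma}

\begin{proof}
Suppose there is. If $\delta T(X)\neq0$ for a field $X$ compactly supported in $U\setminus B$, its flow lowers the area by a fixed multiple of $t$ while adding at most $t$ to the length. Combined with $R$, this contradicts minimality. So $T$ is stationary in $U\setminus B$.

Choose $q\in U\setminus B$ at which $S$ has an approximate tangent $Q\cur\ell$, with $Q\geq1$. By the monotonicity formula, some sequence $T_j=T_{q,r_j}$ with $r_j\to0$ converges to a stationary area-minimizing cone $\mathbf C$ with boundary $Q\cur\ell$. Cones of type (b) are not stationary, so $\mathbf C$ has type (a).

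Fix a small $\eta>0$ and let $f=\rho-\eta(1-s^2)$. On $\{0<f<\eta^3\}$ we have $|\nabla f|^2\leq1+8\eta^2$, and this set has $\|\mathbf C\|$-measure at most $2Q\eta^3(1+\eta^2)$. Hence there is $t_j\in(0,\eta^3)$ such that the slice of $T_j$ by $\{f=t_j\}$ has mass at most $2Q(1+6\eta^2)+o(1)$. Remove $T_j\res\{f<t_j\}$. This adds the slice to the thread, deletes thread of length at least $2Q-o(1)$, and deletes area at least $\frac43Q\eta-o(1)$.

At the original scale, for large $j$, the length has grown by at most $t=13Q\eta^2r_j$ and the area has dropped by at least $Q\eta r_j^2$. Recovering the length $t$ in $B$ costs area at most $169KQ^2\eta^4r_j^2$. For small $\eta$ this contradicts minimality.
\end{proof}

\begin{lemma}\label{l:mult}
Either Theorem~\ref{th:main} holds with alternative {\rm(i)}, or there is $\kappa>0$ with the following property. For every point $p$ there are a closed ball $B$ centred at $p$ and $K>0$ such that
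\begin{equation}\label{eq:penal}
\Delta L+\kappa\,\Delta A\geq-K(\Delta L)^2
\end{equation}
whenever $\spt R\subset B$ and $|\Delta L|\leq1/K$.
\end{lemma}

\begin{proof}
Suppose $\delta S=0$ in $U$. By \cite{AA}, $S$ is a locally finite network of segments in $U$. Since $\partial S=0$ there, each vertex has incoming and outgoing segments. If an incoming and an outgoing segment formed a corner, cutting it would contradict Lemma~\ref{l:cheap}. So $S$ is locally a straight segment with constant multiplicity.

Otherwise, a partition of unity gives a smooth field $X_0$, supported in an arbitrarily small ball of $U$, with $\delta S(X_0)=1$. The Lagrange multiplier rule gives $\delta T=-\lambda\,\delta S$ in $U$. If $\lambda\leq0$, the flow of $-X_0$ contradicts Lemma~\ref{l:cheap}. So $\lambda>0$, and we put $\kappa=1/\lambda$.

Deform $T$ by the flow of a field $X$ compactly supported in $U$, and restore its boundary with the strip swept out by $S$. This gives $|\delta T(X)|\leq\int|X|\,d\|S\|$. Hence $\delta S$ is a nonzero vector measure without atoms, and we may take $\spt X_0$ disjoint from a ball $B$ centred at $p$. Given $R$, the flow of $X_0$ for a time $-\Delta L+O(\Delta L^2)$ restores the length and changes the area by $\lambda\Delta L+O(\Delta L^2)$. Minimality gives \eqref{eq:penal}.
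\end{proof}

From now on we assume the second alternative. We identify a map $\gamma$ from an interval to $\R^2$ with its graph, oriented by increasing $s$.

\begin{lemma}\label{l:strands}
Let $p\in\spt S\setminus\spt\partial S$. After a rigid motion taking $p$ to the origin, there are $Q\geq1$ and $\Lambda$ such that, near the origin,
\[
S=\sum_{k=1}^Q\cur{\gamma_k},\qquad \gamma_k\in C^{1,1},\quad \gamma_k(0)=\gamma_k'(0)=0,\quad|\gamma_k''|\leq\Lambda .
\]
Wherever two of the $\gamma_k$ agree, so do their derivatives.
\end{lemma}

\begin{proof}
Shrink $B$ so that it misses $\spt\partial S$, the current $S\res B$ is integral, and $\|S\|(B)$ is less than both $1/(2K)$ and $1/(4\kappa)$. Since $\Delta L\geq-\|S\|(B)$, inequality \eqref{eq:penal} gives $\Delta L\geq-2\kappa\M(R)$ for every $R$ supported in $B$.

Let $c:[0,l]\to B$ be a unit speed curve with $\M(S-\cur c)=\M(S)-l$. Let $d$ be the length of its chord and $v$ the mean of $c'$, and put $E=\int|c'-v|^2=l-d^2/l$. The linear homotopy from $c$ to its chord has area at most $l\sqrt{lE}$. Hence $E\leq2(l-d)\leq4\kappa l^{3/2}E^{1/2}$, that is,
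\[
E\leq16\kappa^2l^3 .
\]
The same holds on every subinterval. By Campanato's criterion, $c'$ is Lipschitz with constant $C\kappa$. The curve cannot be closed, since then $E=l$ and $l\geq1/(4\kappa)$.

By \cite[4.2.25]{F}, $S\res B$ is therefore a finite sum, with additive masses, of simple $C^{1,1}$ arcs ending on $\partial B$. If two of them meet, we may follow one up to the common point and then the other. The estimate applies to this curve too, so the two unit tangents agree. It remains to discard the arcs that miss $p$.
\end{proof}

The number $Q$ is the density of $S$ at $p$. We now fix $p=0\in\spt S\cap U$ and use these coordinates.

\begin{lemma}\label{l:cone}
For $q=(s_0,0)$ near the origin and small $0<t<t_0$,
\begin{equation}\label{eq:mono}
\frac{\|T\|(B_t(q))}{t^2}\leq\frac{\|T\|(B_{t_0}(q))}{t_0^2}+C\Big(\frac{s_0^2}{t}+t_0\Big).
\end{equation}
As $r\to0$, $T_r$ converges to a cone $\mathbf C$ of type {\rm(a)} or {\rm(b)}. There is $\alpha>0$ such that
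\begin{equation}\label{eq:height}
\dist(x,\spt\mathbf C)\leq C|x|^{1+\alpha}\qquad\text{for }x\in\spt T\text{ near }0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\mu(t)=\|T\|(B_t(q))$. The cone from $q$ over $S\res B_t(q)$ has area at most $Ct(s_0^2+t^2)$. Comparing $T\res B_t(q)$ with the cone over its boundary gives $\mu\leq\frac t2\mu'+Ct(s_0^2+t^2)$ for almost every $t$. Integration gives \eqref{eq:mono}.

Subtract from $T$ the ruled strips between $\ell$ and the strands. The result $\widehat T$ has boundary $Q\cur\ell$ near $0$, and $\|T-\widehat T\|(B_r)\leq Cr^3$. For $Y$ supported in $B_r$ we get $\|\widehat T\|(B_r)\leq\|\widehat T+\partial Y\|(B_r)+Cr^3$. By \eqref{eq:calib}, Theorem~\ref{th:DNS} applies to $\widehat T$. Taking $\beta\leq1$, its conclusion also holds for $T$.

Let $x\in\spt T_r\cap B_{1/2}$, and suppose that $d=\dist(x,\spt\mathbf C)>2\Lambda r$. In $B_{d/2}(x)$ the current $T_r$ has no boundary and equals $R_r+\partial Y_r$. Slice $Y_r$ by a suitable sphere centred at $x$, of radius between $d/4$ and $d/2$. Minimality and the interior density bound give
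\[
\pi d^2/16\leq\|R_r\|(B_1)+\tfrac4d\|Y_r\|(B_1).
\]
So $d^3\leq Cr^\beta$, and \eqref{eq:height} follows with $\alpha=\beta/3$.
\end{proof}

\subsection{Embeddedness of the movable boundary}\label{sub:emb}
The main step is to show that, in a tangent cone of type (a), all the $w_k$ coincide. At distance $r$ from the origin the strands are $O(r^2)$ apart, so we must describe the film down to distance of order $r^2$ from the axis. This is finer than what \eqref{eq:height} provides. As in \cite{BHR}, it is convenient to view the sheets as rotational graphs.

\begin{lemma}\label{l:sheets}
Suppose $\mathbf C=\sum_k\cur{H_{w_k}}$. There are $A,r_0>0$ such that, for $\Omega=\{|s|<r_0,\ As^2<\rho<r_0\}$, the current $T\res\Pi^{-1}(\Omega)$ is the sum of $Q$ smooth minimal surfaces
\[
\{(s,\rho\,w_ke^{i\varphi_k(s,\rho)}):(s,\rho)\in\Omega\},
\]
oriented by $ds\wedge d\rho$. They satisfy $\rho|D\varphi_k|\leq\frac12$, and $\varphi_k(rs,r\rho)\to0$ locally uniformly in $\{\rho>0\}$ as $r\to0$.
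\end{lemma}

\begin{proof}
Let $x_j=(s_j,y_j)\in\spt T$ tend to $0$, with $\rho_j=|y_j|>0$ and $s_j^2/\rho_j\to0$. We claim that $\langle ds\wedge d\rho,\vec T(x_j)\rangle\to1$.

Rescale $T$ by $\rho_j$ about $(s_j,0)$. The rescaled strands converge to $\ell$ in $C^1_{\rm loc}$. Apply \eqref{eq:mono} and let $j\to\infty$, then $t_0\to0$. A subsequence of the rescaled currents converges to some $T_\infty$ with $\partial T_\infty=Q\cur\ell$ and $\|T_\infty\|(B_t)\leq Q\pi t^2/2$ for all $t$. So equality holds in \eqref{eq:calib}, and $\langle ds\wedge d\rho,\vec T_\infty\rangle=1$ off the axis. The rescaled points $x_j$ lie at distance one from the axis, where the convergence is smooth. The claim follows.

Thus, for $A$ large and $r_0$ small, $\spt T\cap\Pi^{-1}(\Omega)$ is a smooth surface on which $\langle ds\wedge d\rho,\vec T\rangle\geq2/\sqrt5$. The restriction of $\Pi$ to it is a proper local diffeomorphism to the simply connected set $\Omega$, hence a trivial finite covering. The area element of a rotational graph is $(1+\rho^2|D\varphi|^2)^{1/2}ds\,d\rho$, which gives the gradient bound. Finally, $T_r\to\mathbf C$ smoothly off the axis. So there are $Q$ sheets, counted with multiplicity, and they can be labelled as stated.
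\end{proof}

The gradient bound still allows a sheet to turn by an angle of order $\log(1/r)$ between $\rho=r$ and $\rho=r^2$. We next show that it does not.

\begin{lemma}\label{l:drift}
There is $C$ such that, for every fixed $n\geq40A$,
\[
\limsup_{r\to0}\ \sup_{|s|\leq r,\ \rho=nr^2}\big(|\varphi_k|+\rho|D\varphi_k|\big)\leq C/n .
\]
\end{lemma}

\begin{proof}
Let $\varphi(s,\rho)=\varphi_k(rs,r\rho)$ on the rectangle $|s|\leq3$, $\rho_0\leq\rho\leq1$, where $\rho_0=10Ar$. Let $M$ be the corresponding sheet of $T_r$, and $\varepsilon=\max\rho|\varphi|$. We know that $|\varphi|\leq o(1)+\frac12\log(1/\rho)$ and that $\varphi\to0$ locally uniformly. Hence $\varepsilon\to0$ as $r\to0$.

Consider the operator $\mathcal Lu=\dv_M(\rho^2\nabla u)$ on $M$. The coordinates are harmonic on $M$ and $\rho^2\nabla\varphi=y_1\nabla y_2-y_2\nabla y_1$, so $\mathcal L\varphi=0$. Since $\rho$ is convex, $\Delta_M\rho\geq0$. Therefore, for $f\geq0$,
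\[
\mathcal L(f/\rho)=\rho\Delta_Mf-f\Delta_M\rho\leq\rho\Delta_Mf,\qquad
\mathcal L\rho\geq\rho\,\Delta_M(\rho^2/2)=\rho(2-|\nabla s|^2)\geq\rho .
\]
Fix $|s_0|\leq2$. These inequalities show that, for every $a\geq0$, the function
\[
F=\frac{a+\varepsilon(s-s_0)^2}{\rho}+\varepsilon(3-2\rho)
\]
satisfies $\mathcal LF\leq0$. Let $a\geq0$ be the least number such that
\[
\rho_0|\varphi(s,\rho_0)|\leq a+\varepsilon(s-s_0)^2\qquad\text{for }|s-s_0|\leq1 .
\]
Then $|\varphi|\leq F$ on the four sides of $\{|s-s_0|\leq1,\ \rho_0\leq\rho\leq1\}$, and so also inside. Using this at $\rho=2\rho_0$ together with the gradient bound, we get for small $r$
\[
\rho_0|\varphi(s,\rho_0)|\leq\rho_0\big(F(s,2\rho_0)+\tfrac12\big)\leq\tfrac a2+\rho_0+\varepsilon(s-s_0)^2 .
\]
The choice of $a$ gives $a\leq2\rho_0$. Hence $|\varphi(s_0,\rho)|\leq2\rho_0/\rho+3\varepsilon$ for $|s_0|\leq2$ and $\rho_0\leq\rho\leq1$.

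In the variables $(s,\rho)$, the minimal surface equation reads
\[
\dv\big(\rho^2(1+\rho^2|D\varphi|^2)^{-1/2}D\varphi\big)=0 .
\]
It is invariant under dilations. Since $\rho|D\varphi|\leq\frac12$, it is uniformly elliptic on the disk of radius $\rho/2$ centred at $(s,\rho)$. Interior estimates bound $\rho|D\varphi|$ at the centre by a constant times $\sup|\varphi|$ on this disk. Taking $\rho=nr$ proves the lemma.
\end{proof}

The maps $z_k^r(s)=r^{-2}\gamma_k(rs)$ are bounded in $C^{1,1}([-1,1])$. Along a sequence $r\to0$ they converge in $C^1$ to some $z=(z_1,\dots,z_Q)\in C^{1,1}$ with $z(0)=z'(0)=0$.

\begin{proposition}\label{p:limit}
Suppose $\mathbf C=\sum_k\cur{H_{w_k}}$, and define $V$ by \eqref{eq:V}. Let
\[
\mathcal F(z)=\int_{-1}^1\big(\tfrac12|z'|^2-\kappa V(z)\big)\,ds .
\]
Then $\mathcal F(z)\leq\mathcal F(z+\zeta)$ for every $\zeta\in C_c^\infty((-1,1),(\R^2)^Q)$.
\end{proposition}

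\begin{proof}
Fix $\zeta$ and a large $n$. We write $\mathcal E$ for any quantity bounded by $C/n+o(1)$, where $C$ does not depend on $n$ and $o(1)$ refers to $r\to0$ with $n$ fixed.

The thread $S_r$ of $T_r$ consists of the graphs of the maps $rz_k^r$. For $|s|\leq1$, the film crosses the cylinder $\{\rho=nr\}$ along the graphs of $Q$ maps $a_k$. Lemma~\ref{l:drift} gives $|a_k/(nr)-w_k|+|a_k'|\leq\mathcal E$. Hence, for $\xi$ in a fixed bounded subset of $\R^2$,
\begin{equation}\label{eq:dist}
|a_k(s)-r\xi|=r(n-\xi\cdot w_k)+r\mathcal E .
\end{equation}
Since $\|\mathbf C\|(\ell)=0$, the mass of $T_r$ in $\{|s|\leq1,\ \rho\leq nr\}$ tends to zero. We can therefore choose an interval $J\subset(-1,1)$, depending on $r$ and containing $\spt\zeta$, such that the slices of $T_r\res\{\rho<nr\}$ at its two ends have mass $o(1)$. Let $Z=\{s\in J,\ \rho<nr\}$.

For almost every $s\in J$, the slice of $T_r\res Z$ is an integral $1$-current whose boundary is, up to sign, $\sum_k(\cur{a_k(s)}-\cur{rz_k^r(s)})$. Its mass is at least $\min_\sigma\sum_k|a_{\sigma(k)}(s)-rz^r_k(s)|$. The coarea inequality and \eqref{eq:dist} give
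\begin{equation}\label{eq:lower}
\|T_r\|(Z)\geq r\int_J\big(Qn-V(z)\big)\,ds-r\mathcal E .
\end{equation}

We now build a competitor whose thread $\widetilde S$ is given by the maps $r(z_k^r+\zeta_k)$. Divide $[-1,1]$ into finitely many intervals, independently of $r$, so that on each of them one permutation $\sigma$ satisfies
\[
\sum_k(z_k+\zeta_k)\cdot w_{\sigma(k)}\geq V(z+\zeta)-1/n .
\]
For $s\in J$ in such an interval, join $r(z_k^r+\zeta_k)(s)$ to $a_{\sigma(k)}(s)$ by a segment. Let $P$ be the sum of the resulting ruled strips, oriented so that they have the new strands as boundary. The area element of a strip is at most $1+\mathcal E^2$ times the length of the segment. Since $n\mathcal E^2\leq C/n+o(1)$, we obtain from \eqref{eq:dist}
\begin{equation}\label{eq:upper}
\M(P)\leq r\int_J\big(Qn-V(z+\zeta)\big)\,ds+r\mathcal E .
\end{equation}
The cycle $\partial(P-T_r\res Z)-(\widetilde S-S_r)$ has mass $o(1)$ and lies in finitely many disks $\{s={\rm const},\ \rho\leq nr\}$. Filling it by cones in these disks costs area $o(r)$. So there is a modification of $T_r$, supported in $\overline Z$, with thread $\widetilde S$.

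Return to the original scale. By \eqref{eq:lower} and \eqref{eq:upper}, this modification has
\[
\Delta A\leq r^3\int_{-1}^1\big(V(z)-V(z+\zeta)\big)\,ds+r^3\mathcal E,\qquad
\Delta L=\frac{r^3}2\int_{-1}^1\big(|z'+\zeta'|^2-|z'|^2\big)\,ds+o(r^3).
\]
The lengths of the strands add because all of them are oriented by increasing $s$. Insert these in \eqref{eq:penal}, divide by $r^3$, and let $r\to0$ and then $n\to\infty$.
\end{proof}

The potential enters $\mathcal F$ with a concave kink, as in the unstable free boundary problem of Monneau and Weiss \cite{MW}. This is why minimality determines the force on each individual strand, even where several strands coincide.

\begin{corollary}\label{c:flat}
In all cases $\mathbf C=(Q+m)\cur{H_w}-m\cur{H_{-w}}$ for some $w$ and some $m\geq0$.
\end{corollary}

\begin{proof}
We must show that the $w_k$ agree in case (a). Choose measurably a permutation $\sigma_s$ attaining the maximum in $V(z(s))$, and let $g_k(s)=w_{\sigma_s(k)}$. Then $V(\xi)\geq g(s)\cdot\xi$ for all $\xi\in(\R^2)^Q$, with equality at $\xi=z(s)$. For $t$ of either sign, Proposition~\ref{p:limit} gives
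\[
0\leq\mathcal F(z+t\zeta)-\mathcal F(z)\leq t\int(z'\cdot\zeta'-\kappa g\cdot\zeta)\,ds+O(t^2).
\]
Hence $z''=-\kappa g$ almost everywhere. The function $t\mapsto V(z(t))-g(s)\cdot z(t)$ has a minimum at $t=s$, so the Lipschitz function $V\circ z$ has derivative $g\cdot z'$ almost everywhere. It follows that $\frac12|z'|^2+\kappa V(z)$ is constant. It vanishes at $s=0$.

Let $\bar z$ and $\bar w$ be the means of the $z_k$ and of the $w_k$, and put $u_k=z_k-\bar z$. Then $\bar z=-\frac12\kappa s^2\bar w$, and so
\[
0=\tfrac12|z'|^2+\kappa V(z)=Q\big(\tfrac12|\bar z'|^2+\kappa\bar z\cdot\bar w\big)+\tfrac12|u'|^2+\kappa V(u)=\tfrac12|u'|^2+\kappa V(u).
\]
Averaging over all permutations gives $V(u)\geq\sum_ku_k\cdot\bar w=0$. Therefore $u\equiv0$. Then $z''=-\kappa g$ shows that $g_k=\bar w$ for every $k$.
\end{proof}

We next show that the tangent sheets coincide, by an argument of Hopf type as in \cite{HS}. Rotate so that $w=(1,0)$. Let $(t,\psi)$ be polar coordinates in the $(s,y_1)$-plane, with $\psi$ measured from the positive $y_1$-axis.

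\begin{lemma}\label{l:hopf}
Near the origin, $T$ is a single graph of multiplicity $Q+m$ over the sector $\{|\psi|\leq\pi/3\}$. Over the opposite sector it is a single graph of multiplicity $m$, or zero if $m=0$. The gradients of these graphs tend to zero at the origin.
\end{lemma}

\begin{proof}
Choose $1<\beta_1<\beta_2<1+\alpha$. Take $\varepsilon>0$ so small that the first positive zero $\psi_0$ of $\cos\beta_1\psi+\varepsilon$ is less than $\pi/2$. On $\{|\psi|\leq\psi_0\}$, the function $h=t^{\beta_2}(\cos\beta_1\psi+\varepsilon)$ satisfies $\Delta h\geq\varepsilon\beta_1^2t^{\beta_2-2}$.

Fix $\psi_1$ with $\max(\psi_0,\pi/3)<\psi_1<\pi/2$. Since $T_r\to\mathbf C$ smoothly off the axis, over $\{|\psi|<\psi_1,\ 0<t<2t_0\}$ the film is a sum of minimal graphs $u_1\leq\dots\leq u_{Q+m}$, for small $t_0$. They satisfy $|Du_j|+t|D^2u_j|\to0$ as $t\to0$. The difference $v=u_{Q+m}-u_1\geq0$ solves an equation $a^{ij}v_{ij}+b^iv_i=0$ with $|a^{ij}-\delta^{ij}|+t|b|\to0$. For small $t_0$, $h$ is a strict subsolution on $\{|\psi|\leq\psi_0\}$.

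If $v\not\equiv0$, then $v>0$ by the strong maximum principle. So $v\geq\eta h$ on the boundary of $\{|\psi|<\psi_0,\ t<t_0\}$ for some $\eta>0$, and hence also inside. But $v\leq Ct^{1+\alpha}$ by \eqref{eq:height}, and $\beta_2<1+\alpha$. Thus $v\equiv0$. The opposite sector is treated in the same way if $m\geq1$. If $m=0$, we use \eqref{eq:height} directly.
\end{proof}

We can now prove the first theorem.

\begin{proof}[Proof of Theorem~\ref{th:main}]
It remains to establish \eqref{eq:structure} and \eqref{eq:thread} near the origin. We argue by induction on $Q$, assuming them at all points of $\spt S\cap U$ of density less than $Q$. This assumption is empty for $Q=1$.

Let $Z=\{|s|<r,\ \rho<r\}$, with $r$ small. By Lemma~\ref{l:hopf}, the film crosses the lateral boundary of $Z$ along one curve of multiplicity $Q+m$, and along one oppositely oriented curve of multiplicity $m$. Let $T^j$ be the part of $T\res Z$ carried by the points of multiplicity at least $j$, taken with multiplicity one. Then $T\res Z=\sum_jT^j$, with additive masses. Inside $Z$, each $\partial T^j$ is supported on the strands.

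Put $d_j=1$ if $m<j\leq m+Q$, and $d_j=0$ otherwise. For $\chi\in C_c^\infty(-r,r)$ the form $\chi(s)\,ds$ is closed, so the full boundary of $T^j$ annihilates it. The lateral boundary contributes $-d_j\int\chi$. From here on $\partial T^j$ denotes the boundary inside $Z$, which thus satisfies
\begin{equation}\label{eq:degree}
\partial T^j(\chi\,ds)=d_j\int\chi\,ds .
\end{equation}

We claim that $\partial T^j=0$ if $d_j=0$, and that otherwise $\partial T^j=\cur{c_j}$ for a $C^{1,1}$ map $c_j$. Let $E$ be the closed set of those $s$ at which all the $\gamma_k$ agree, and let $J$ be a component of $(-r,r)\setminus E$. Over $J$ the thread has density less than $Q$. By induction, any two strands are either equal or disjoint over $J$, and $\partial T^j$ has coefficient $0$ or $1$ along each of the distinct arcs. By \eqref{eq:degree}, these coefficients add up to $d_j$.

If $d_j=1$, define $c_j$ to be the arc with coefficient one over each $J$, and $c_j=\gamma_1$ on $E$. All the strands have the same value and derivative on $E$, so $c_j\in C^{1,1}$. For every $j$, the locally flat cycle $\partial T^j-d_j\cur{c_j}$ is supported in the graph of $\gamma_1$. By the constancy theorem \cite[4.1.31]{F} it is a multiple of $\cur{\gamma_1}$, and by \eqref{eq:degree} it is zero. This proves the claim. In particular $S=\sum_{j=m+1}^{m+Q}\cur{c_j}$ in $Z$.

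Each $T^j$ is area-minimizing. For $j\leq m$ it has no boundary and its support contains the origin, so its density there is at least $1$. For $m<j\leq m+Q$ its density is at least $\frac12$, by Theorem~\ref{th:HS}. The density of $T$ is $m+Q/2$, so all these are equalities. The cycle $\sum_{j>m+Q}T^j$ has density zero, and therefore vanishes near the origin. Thus, near the origin, $T^j=\cur{M_j}$, where $M_j$ is a minimal disk for $j\leq m$, and a $C^{1,\alpha'}$ surface with boundary $c_j$ for $m<j\leq m+Q$, with $\alpha'>0$. By construction $M_{j+1}\subset M_j$.

Now parametrize $c_j$ by arclength, and deform the single layer $T^j$ by the flow of a field supported near the origin. The lengths of the strands still add, and the area of the sum is at most the sum of the areas. So \eqref{eq:penal} gives $\delta\cur{c_j}+\kappa\,\delta T^j=0$, which means $c_j''=\kappa\nu_j$. Hence $c_j\in C^{2,\alpha'}$, and then $M_j\in C^{2,\alpha'}$ by boundary Schauder theory. Iterating, both are smooth.

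Extend the unit normal $N$ of $M_{m+1}$ to a smooth field near the origin. Since the surfaces are nested, every $c_j$ solves
\[
c''=\kappa\,c'\times N(c),\qquad c(0)=0,\quad c'(0)=(1,0,0).
\]
So all the $c_j$ are the same curve $c$. Near the origin, $M_{m+1},\dots,M_{m+Q}$ are then the same surface $M^+$.

For analyticity we pass to the conjugate surface, as in \cite{DHL,BHR}. Along the boundary, its position vector has derivative $\pm\nu$, so it equals $\pm c'/\kappa$ up to a translation. The conjugate surface therefore meets a sphere of radius $1/\kappa$ orthogonally. A minimal surface that is smooth up to its boundary and meets an analytic surface orthogonally extends analytically across it \cite[Chapter 2]{DHT}. Hence $c$ is analytic and $M^+$ extends to an embedded minimal disk. By unique continuation this disk agrees with $M_1,\dots,M_m$ near the origin. This gives \eqref{eq:structure}.
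\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:extreme}]
Projection onto a ball containing $\Gamma$ does not increase length, and it strictly decreases any area outside the ball. So $\spt T$ lies in the convex hull of $\Gamma$. Let $x\in\Gamma$ not be an endpoint. Let $e$ be the inner normal of the convex surface at $x$, and $e'$ a unit vector orthogonal to $e$ and to $\Gamma$ at $x$. For $x'\in\Gamma$ we have
\[
|(x'-x)\cdot e'|\leq C|x'-x|^2\leq C'(x'-x)\cdot e .
\]
Hence $\spt T$ lies in a wedge of angle less than $\pi$ whose edge is the tangent line at $x$.

Let $T'$ be the part of $T$ carried by the points of multiplicity at least two, taken with multiplicity one. We will show that $\M(S-\partial T')\leq\M(S)$. Comparing $T$ with $T-T'$ then gives $T'=0$.

In $U$, the current $\partial T'$ is a part of $S$, by \eqref{eq:structure}. Near a point of $\Gamma\setminus\spt S$ we have $T'=0$, by Theorem~\ref{th:HS} and the wedge property. The rest of $\partial T'$ is an integral flat $1$-chain supported in $\Gamma\cap\spt S$. Since $\Gamma$ is a $C^2$ curve, this chain is rectifiable.

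At almost every point of $\Gamma\cap\spt S$, the currents $\Gamma$, $S$ and $\partial T'$ have tangents $\cur\ell$, $a\cur\ell$ and $b\cur\ell$, with $a,b\in\mathbb Z$. By Lemma~\ref{l:strands}, $a\neq0$ and the strands are tangent to $\ell$. So \eqref{eq:mono} holds there with $s_0=0$, and $T$ has a tangent cone with boundary $(1+a)\cur\ell$. Since it lies in a wedge, this cone is a sum of $|1+a|$ half-planes with the same orientation. A corresponding blow-up of $T'$ is a part of it with boundary $b\cur\ell$. Thus $b$ lies between $0$ and $1+a$. As $a\neq0$, this implies $|a-b|\leq|a|$, which completes the proof.
\end{proof}

\subsection{Finiteness of the number of crescents}
Fix an Alt minimizer, with $\kappa$ as in Theorem~\ref{th:alt}, and let $k_1=\max k$. We follow the plan proposed by Stephens \cite{St}, which is to show that short crescents straddle local maxima of $k$. We prove that $k>\kappa$ somewhere on a short crescent, and that $k\leq\kappa$ at its ends. The convex hull property below is in \cite{St}, where the coordinates $(\sigma,\rho)$ of Proposition~\ref{p:inside} are also used to estimate areas.

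\begin{lemma}\label{l:hull}
A crescent with interval $I$ lies in the convex hull of $\Gamma(I)$, and $|\gamma|\leq|I|$.
\end{lemma}

\begin{proof}
If the crescent left a half-space containing $\Gamma(I)$, projecting onto that half-space would lower its Dirichlet integral without lengthening the thread. If $|\gamma|>|I|$, we could delete the crescent.
\end{proof}

\begin{proposition}\label{p:inside}
If a crescent has $k_1|I|\leq1/10$, then $k>\kappa$ somewhere in $I$.
\end{proposition}

\begin{proof}
Suppose not. Then $k\leq\kappa_1:=\min(\kappa,k_1)$ on $I$. Let $x$ lie in the convex hull of $\Gamma(I)$. The function $\sigma\mapsto(x-\Gamma(\sigma))\cdot\Gamma'(\sigma)$ is nonnegative at the left end of $I$ and nonpositive at the right end, and its derivative is at most $-9/10$. So it has a unique zero $\sigma(x)\in I$, which is a $C^1$ function of $x$. Put
\[
Y=x-\Gamma(\sigma),\qquad\rho=|Y|,\qquad\tau=\Gamma'(\sigma),\qquad\mu=Y\cdot\Gamma''(\sigma).
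\]
Then $|\mu|\leq\kappa_1\rho\leq k_1\rho\leq1/10$, and
\[
\nabla\sigma=\frac{\tau}{1-\mu},\qquad DY={\rm Id}-\frac{\tau\otimes\tau}{1-\mu}.
\]

The crescent $X$ is conformal and harmonic, with rectifiable boundary. Its complex derivative therefore belongs to the Hardy space of exponent one, so $\nabla X$ converges in $L^1$ on circles approaching the boundary. This justifies the integrations by parts that follow. Since $Y$ vanishes on the wire and $\gamma''=\kappa\nu$,
\begin{equation}\label{eq:poho}
\kappa\int_X\dv_XY=\kappa\int_\gamma Y\cdot\nu=-\int_\gamma\gamma'\cdot DY\gamma' .
\end{equation}

We estimate both sides. First,
\[
\dv_XY\geq2-\frac1{1-\mu}\geq1-2k_1\rho>0 .
\]
In particular $h=\max_\gamma\rho$ is positive. The form $(1-3k_1\rho)\,d\rho\wedge d\sigma$ has norm at most $(1-3k_1\rho)/(1-k_1\rho)\leq1-2k_1\rho$. Orient $\gamma$ from the left end of $\Gamma(I)$ to the right end, and denote derivatives along it by dots. Stokes' theorem gives
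\begin{equation}\label{eq:stokes}
\int_X\dv_XY\geq\int_\gamma\big(\rho-\tfrac32k_1\rho^2\big)\dot\sigma .
\end{equation}
Next put $u=\gamma'\cdot\tau$. Then $\dot\sigma=u/(1-\mu)$, so $|\dot\sigma|\leq10/9$. Also $\dot\rho^2\leq1-u^2$, because $\nabla\rho\perp\tau$. Hence
\begin{equation}\label{eq:along}
\gamma'\cdot DY\gamma'=1-u^2-u\mu\dot\sigma\geq\dot\rho^2-\kappa_1\rho|\dot\sigma| .
\end{equation}
Since $|\gamma|\leq|I|=\int_\gamma\dot\sigma$, the subset of $\gamma$ where $u<0$ has length at most
\[
\int_\gamma(1-u)\leq\int_\gamma(\dot\sigma-u)=\int_\gamma\mu\dot\sigma\leq\tfrac{10}9k_1h|I| .
\]
Combining this with \eqref{eq:poho}, \eqref{eq:stokes}, \eqref{eq:along} and $\kappa\geq\kappa_1$, we find
\[
\int_\gamma\dot\rho^2\leq\kappa_1\int_\gamma\rho(|\dot\sigma|-\dot\sigma)+\tfrac32\kappa_1k_1\int_\gamma\rho^2|\dot\sigma|\leq5k_1^2h^2|I| .
\]
But $\rho$ vanishes at both ends of $\gamma$, so the left side is at least $4h^2/|I|$. This contradicts $k_1|I|\leq1/10$.
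\end{proof}

Let $k_0=\min k$ if this number is positive, and $k_0=\kappa$ otherwise. Choose $0<W\leq1/(10k_1)$ such that $|\Gamma''(s)-\Gamma''(s')|\leq k_0/10$ whenever $|s-s'|\leq W$. We call a crescent \emph{short} if $|I|\leq W$.

\begin{proposition}\label{p:ends}
Let $b\in(0,|\Gamma|)$ be an endpoint of the interval of a crescent. If every crescent whose interval has $b$ as an endpoint is short, then $k(b)\leq\kappa$.
\end{proposition}

\begin{proof}
By symmetry we may assume that $b$ is the right end of the interval of a crescent $X$. Suppose $k(b)>\kappa$, so that $k(b)\geq k_0$. Choose coordinates with $\Gamma(b)=0$, $\Gamma'(b)=e_1$ and $\Gamma''(b)=k(b)e_2$. For $|s-b|\leq W$, the choice of $W$ gives
\[
\Gamma_2''>|\Gamma_3''|,\qquad\Gamma_1'>0,\qquad\Gamma_1'\Gamma_2''-\Gamma_2'\Gamma_1''>0 .
\]
So this arc of the wire projects onto the graph $x_2=f(x_1)$ of a convex function with $f(x_1)=\frac12k(b)x_1^2+o(x_1^2)$. Its convex hull lies in
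\[
G=\{x_2\geq|x_3|,\ x_2\geq f(x_1)\}.
\]
By Lemma~\ref{l:hull}, so do the crescents that have $b$ as an endpoint.

Parametrize the free arc $\gamma$ of $X$ by arclength, starting at the origin. Since $|\gamma''|=\kappa$, it has a unit tangent $v=\gamma'(0)$. If $v_2=0$, then $v_3=0$ and $v=\pm e_1$. We would get
\[
\tfrac12\kappa t^2\geq\gamma_2(t)\geq f(\gamma_1(t))=\tfrac12k(b)t^2+o(t^2),
\]
which is false. Hence $v_2>0$.

For arbitrarily small $t$ we choose a point $q$ of the thread on the other side of the origin, as follows. If another crescent starts at $b$, let $q$ be the point at distance $t$ along its free arc. If not, there are arbitrarily small $t$ such that $b+t$ is interior to no interval of a crescent, and we take $q=\Gamma(b+t)$. In both cases $|q|\leq t$ and $q_2\geq0$, and the thread between $\gamma(t)$ and $q$ has length at least $2t-o(t)$. Since $v_2>0$, we have $|\gamma(t)-q|\leq(2-\eta)t$ for a fixed $\eta>0$.

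Replace this portion of the thread by its chord, and fill the resulting curvilinear triangle by a disk of area $O(t^2)$. In the first case this merges the two crescents. In the second case it extends $X$ along $\Gamma([b,b+t])$, and we discard any crescents attached there. We have saved length at least $\eta t/2$. Use it to move $\gamma$ into the film near a fixed unbranched point of the free arc. This lowers the area by a fixed multiple of $t$, which contradicts minimality for small $t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:finite}]
At most $|\Gamma|/W$ crescents are not short. Set aside these, the crescents adjacent to them, and those that reach an endpoint of the wire. This makes at most $3|\Gamma|/W+2$ crescents.

Let $I$ be the interval of any other crescent. By Propositions~\ref{p:inside} and \ref{p:ends}, $k\leq\kappa$ at both ends of $I$ and $\max_Ik>\kappa$. So $I$ contains a local maximum point of $k$ with value greater than $\kappa$. A continuous function is constant on each component of its set of local maximum points. Hence the interior of $I$ contains a whole such component. Since the interiors of the intervals are disjoint, the number of crescents is at most
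\[
n_\Gamma+3|\Gamma|/W+2 .
\]
When $k>0$, the number $W$ depends only on $\min k$, $\max k$ and the modulus of continuity of $\Gamma''$.
\end{proof}

\end{document}
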